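\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\LL}{\mathbb L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\I}{\mathrm i}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\ti}{\tilde}
\newcommand{\ii}{^{-1}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
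\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\title{\bf Analytic classification of resonant germs\\ along a parabolic curve,\\ with arbitrary small denominators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider germs of holomorphic diffeomorphisms of $\C^{1+\nu}$ whose eigenvalues $1,q_1,\dots,q_\nu$ lie on the unit circle and which are parabolic along a formal invariant curve. The $q_j$ may be resonant or arbitrarily Liouvillean, and the curve may diverge. Such a germ has residues $\al_1,\dots,\al_\nu$ and two Stokes series, which extend the Ecalle--Voronin invariants. We prove that the Stokes series decide whether a formal conjugacy converges as soon as the $\IM\al_j$ are all positive or all negative. In dimension two this only means that the residue is not real. No arithmetical condition on the eigenvalues and no attraction hypothesis is needed. For almost all values of the formal invariants, in any dimension, the same holds when the Stokes series are trivial. Finally, for every positive rational residue and every irrational rotation, there are germs with trivial Stokes series whose normalization diverges. Thus no Diophantine condition on the eigenvalues can replace the hypothesis on the residues.
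\end{abstract}

\tableofcontents

\section{Introduction}

This article is about the analytic classification of germs of diffeomorphisms in several complex variables when resonance and small denominators are both present. We show that, for a large class of germs, the invariants produced by the resonance are complete, however small the denominators may be.

\subsection{Overview}

Normalizing series diverge for two classical reasons. The first is the presence of small denominators. A non-resonant germ is analytically linearizable under Bruno's arithmetical condition, which is optimal in dimension one \cite{Yo}. The second is resonance. A germ $x\mapsto x-x^2+\cdots$ can be normalized on two sectors, and the transition maps between them determine its analytic class \cite{Ec81,Vo}. Planar saddle-nodes are classified in the same way \cite{MR}.

Ecalle \cite{Ec85,Ec92} attached invariants of this kind to resonant germs in any dimension. They are computed order by order in the directions transverse to the resonance. If two germs have the same invariants, it remains to sum over all transverse orders, and at this point the small denominators come back. Fauvet, Menous and Sauzin \cite[\S1.3]{FMS}, after treating the non-resonant case, propose to carry out Ecalle's program for resonant spectra, beginning with the simply resonant ones. They expect that an arithmetical condition is needed in general.

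We deal with germs which, in formal coordinates $(x,w)\in\C\times\C^\nu$, read
\[
F(x,w)=\Big(x-x^2+O(x^3)+O(w),\ \ q\,\big(I+\al x+O(x^2)\big)w+O(w^2)\Big),
\]
where $q$ and $\al$ are diagonal matrices and $|q_j|=1$. This includes the generic simply resonant germs with eigenvalues $(1,q)$ and the generic germs tangent to the identity. The invariants take the form of two formal series $S_0,S_1$, the \emph{Stokes series}. Under a mild non-resonance assumption on $\al$, which is void in the simply resonant case, we obtain the following results.

\smallskip
\noindent-- If the $\IM\al_j$ are all positive or all negative, a formal conjugacy converges if and only if it preserves the Stokes series (Theorem~\ref{thm:P}). This holds for \emph{every} $q$. In $\C^2$ it gives a complete system of analytic invariants for all germs with eigenvalues $(1,e^{2\pi\I\theta})$, $\theta\notin\mathbb Q$, and non-real residue.

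\smallskip
\noindent-- For every $q$ and almost all values of the formal invariants, a formal conjugacy between germs with trivial Stokes series converges (Theorem~\ref{thm:B}). A Bruno condition is used here, but it restricts the residues and leaves the eigenvalues free.

\smallskip
\noindent-- If $\nu=1$ and $\al$ is a positive rational number, the Stokes series are incomplete for every irrational $\theta$, Diophantine or not (Theorem~\ref{thm:C}).

\smallskip
We do not prove, or use, the convergence of the sectorial normalizations, which are formal series in~$w$. We build instead non-canonical normalizations on tubes of radius $\ka^me^{-\ka|\IM(1/x)|}$ about the parabolic curves, with $\ka$ small. On such tubes there are no small denominators. Read in these charts, the formal conjugacy has only frequencies $|\om|\le\ka d$ in transverse degree~$d$. Its size therefore hardly changes when $x$ turns once around the origin, while the monodromy $e^{2\pi\I\al}$ enlarges its radius of convergence by a definite factor. Repeating this at all scales~$\ka$ gives convergence.

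\subsection{Plan}

\noindent-- Section~\ref{sec:pb} introduces the germs and the conditions on their residues, and compares the setting with earlier work.\\[.6ex]
-- Section~\ref{sec:formal} defines the Stokes series. Their existence (Proposition~\ref{prop:S}) is proved in Section~\ref{sec:thin}.\\[.6ex]
-- Section~\ref{sec:main} contains the three theorems and their corollaries, with proofs up to one deferred estimate, Proposition~\ref{prop:key}.\\[.6ex]
-- Section~\ref{sec:thin} constructs the normalizations on thin tubes.\\[.6ex]
-- Section~\ref{sec:est} proves Proposition~\ref{prop:key}.\\[.6ex]
-- Appendix~\ref{app} gives the order-by-order constructions used in Section~\ref{sec:formal}.

\subsection{Outlook}

Several parts of the program are not settled here. We do not describe which Stokes series occur (the synthesis problem). We do not treat resonant monomials involving several variables, higher orders of tangency along the curve, or eigenvalues off the unit circle. When the residues are real, or have imaginary parts of both signs, our positive result covers only trivial Stokes series. In dimension two it would be interesting to know the exact set of real residues for which the invariants are complete.

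\section{The classification problem for neutral germs with a parabolic curve}\label{sec:pb}

For $n\in\Z^\nu$ we write $|n|=n_1+\dots+n_\nu$, whereas $|Y|$ is the sup norm of $Y\in\C^\nu$. The canonical basis of $\Z^\nu$ is $e_1,\dots,e_\nu$. Vectors $q,\al\in\C^\nu$ also stand for diagonal matrices, and we set $q_0=1$, $\al_0=0$, $e_0=0$.

\subsection{Germs of type $(q,\al)$}

We fix $q$ with $|q_1|=\dots=|q_\nu|=1$, and $\al\in\C^\nu$ such that
\begin{equation}\label{NR}
0\le j\le\nu,\quad n\in\N^\nu\setminus\{e_j\},\quad q^n=q_j\quad\Longrightarrow\quad \al\cdot n-\al_j\notin\Z .
\end{equation}

\begin{Def}
A \emph{germ of type $(q,\al)$} is a germ $F$ of holomorphic diffeomorphism of $(\C\times\C^\nu,0)$ with $\mathrm dF(0)=\diag(1,q)$, together with a formal curve $\Gamma=\{y=\ti\ga(x)\}$, $\ti\ga=O(x^2)$, such that in the coordinates $x$ and $w=y-\ti\ga(x)$
\begin{gather*}
F(x,w)=\big(\ti f(x)+O(w),\ \ti B(x)w+O(w^2)\big),\\
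\ti f=x-x^2+O(x^3),\qquad \ti B=q(I+\al x)+O(x^2).
\end{gather*}
The $\al_j$ are its \emph{residues}. We put $z=1/x$ and define $\rho\in\C$ by $1/\ti f(1/z)=z+1+\rho/z+O(z^{-2})$. A \emph{formal conjugacy} between two such germs is a formal diffeomorphism $\ti H$ with $\ti H\circ F=F'\circ\ti H$ and $\ti H(\Gamma)=\Gamma'$. It preserves $\rho$.
\end{Def}

\begin{exa}\label{ex:simple}
Call $(1,q)$ \emph{simply resonant} if $q^n\neq q_j$ for all $0\le j\le\nu$ and $n\in\N^\nu\setminus\{e_j\}$. Then \eqref{NR} is void. Take a germ with linear part $\diag(1,q)$ whose first component contains the monomial $x^2$. By the Poincar\'e--Dulac theorem, a polynomial change of coordinates makes it a germ of type $(q,\al)$ for some $\al$, and $\Gamma$ is unique. The germ is formally conjugate (cf.~\cite{BZ}) to
\begin{equation}\label{NF}
F_*=\diag(1,q)\circ\exp X_*,\qquad X_*=\frac{-x^2\partial_x+x\sum_j\al_jy_j\partial_{y_j}}{1-\rho x}.
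\end{equation}
\end{exa}

\begin{exa}\label{ex:tangent}
Let $F=\id+P_2+\cdots$, where the quadratic part $P_2$ has a non-degenerate characteristic direction. Choose linear coordinates with $P_2(1,0)=(-1,0)$. Suppose that the derivative in $y$ of the $y$-component of $P_2$ at $(1,0)$ is a diagonal matrix $\al$ satisfying \eqref{NR} for $q=(1,\dots,1)$. The matrices $\al+lI$, $l\in\N$, are invertible, so there is a unique formal invariant graph tangent to the $x$-axis, and $F$ is of type $(q,\al)$. The directors of \cite{Ha} are the numbers $-1-\al_j$.
\end{exa}

\subsection{Conditions on the residues}

Our main condition puts $e^{2\pi\I\al}$ in the Poincar\'e domain:
\begin{equation}\tag{P}\label{P}
\text{$\IM\al_1,\dots,\IM\al_\nu$ are all positive or all negative.}
\end{equation}
For $\nu=1$ it says that $\al\notin\R$, and it implies \eqref{NR}. The second condition involves the lattice
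\[
\LL=\{(n,\om)\in\Z^\nu\times\R\mid q^ne^{\I\om}=1\}\simeq\Z^{\nu+1}.
\]
Let $\beta(l)$ be the smallest of $1$ and the numbers $\dist(\al\cdot n+\I\rho\om,\Z)$, where $(n,\om)\in\LL$ and $0<\sum_j|n_j|+|\om|\le l$. The condition is
\begin{equation}\tag{B}\label{B}
\sum_{l\ge1}\frac1{l(l+1)}\log\frac1{\beta(l)}<\infty .
\end{equation}
It too implies \eqref{NR}. The values of $\al\cdot n+\I\rho\om$ on a basis of $\LL$ are linear coordinates on the space of all $(\al,\rho)$. Hence, for \emph{each} $q$, condition \eqref{B} holds for almost every $(\al,\rho)\in\C^{\nu+1}$.

\subsection{Comparisons}

The formal integral and the invariants of Section~\ref{sec:formal} are due to Ecalle \cite{Ec85}, who defines them by alien derivations. We define them by transition maps, and neither use nor prove resurgence. Ecalle presents them as a complete system of \emph{holomorphic} invariants, as opposed to the further invariants that small denominators may create. In the situation of Example~\ref{ex:tangent}, where $q$ produces no small denominators, we therefore claim no priority for the completeness statement. What is new is completeness for arbitrary $q$, and its failure in Theorem~\ref{thm:C}.

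The geometric approach goes through holomorphic normalizations on sectorial domains. It was developed for $1$-resonant vector fields by Stolovitch \cite{St} and by Braaksma and Stolovitch \cite{BS}. Chatal and Stolovitch \cite{CS} have recently treated $1$-resonant diffeomorphisms with eigenvalues on the unit circle. These works allow resonant monomials that we do not consider. Normalization on the product of a sector and a polydisc cannot, however, dispense with arithmetic. For instance, a bounded normalization of
\[
(x,y)\mapsto\Big(\frac x{1+x},\ (1+x)^\al(qy+y^2)\Big)
\]
on such a product, of the form $(x,y+O(y^2))$, would linearize $qy+y^2$ in the limit $x\to0$. This is impossible when $q$ violates Bruno's condition \cite{Yo}. Theorem~\ref{thm:P} applies to this germ for all $q$ and all $\al\notin\R$, whether the curve attracts nearby orbits ($\RE\al<0$) or repels them.

Some ideas are borrowed. Turning around the origin imitates the holonomy of a separatrix \cite{MM}, although a diffeomorphism has no leaves along which to lift a loop. Thin tubes play the role of the negative normal bundles of \cite{Gr}. Lemma~\ref{lem:solve} is a weighted form of Lazutkin's solution of difference equations in a strip (see \cite{Ge}). The parameter argument in Theorem~\ref{thm:C} comes from \cite{Il,PM}.

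\section{Formal integrals and Stokes series}\label{sec:formal}

\subsection{The formal integral and its sectorial lifts}

The model dynamics is $\tau(t,Y)=(t+1,qY)$ on $\C\times\C^\nu$. Let $\cD$ be the group of maps $(t,Y)\mapsto(t+s,c_1Y_1,\dots,c_\nu Y_\nu)$ with $s\in\C$ and $c_j\in\C^*$. We often omit the sign $\circ$. The next two propositions are proved in Appendix~\ref{app}.

\begin{prop}\label{prop:formal}
The equation $\ti\Psi\circ F=\tau\circ\ti\Psi$ has a solution $\ti\Psi=(\ti t,\ti Y)$ with
\[
\ti t\in z-\rho\log z+\C((x))[[w]],\qquad \ti Y_j\in z^{-\al_j}\C((x))[[w]],
\]
such that $\ti t|_{w=0}=z-\rho\log z+O(x)$ and $\ti Y=z^{-\al}\big((I+O(x))w+O(w^2)\big)$. Every solution in these spaces has the form $(\ti t+s,c_1\ti Y_1,\dots,c_\nu\ti Y_\nu)$.
\end{prop}

Any $D\circ\ti\Psi$ with $D\in\cD$ is called a \emph{formal integral} of $F$. A formal conjugacy has the form $(x+O(x^2)+O(w),J(x)w+O(w^2))$ with $J(0)$ invertible. It therefore pulls formal integrals back to formal integrals.

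Fix a formal integral $\ti\Psi$. For $k=0,1,2$ let
\[
\Omega_k=\{z\mid |\arg((-1)^kz-R)|<3\pi/4\},
\]
with the branch of $\log z$ for which $|\arg z-k\pi|<\pi$. Asymptotic expansions are uniform as $z\to\infty$, and \emph{flat} means asymptotic to~$0$.

\begin{prop}\label{prop:lift}
For $R$ large there is a unique holomorphic $\ga_k$ on $\Omega_k$, asymptotic to $\ti\ga$, whose graph is invariant under $F^{(-1)^k}$. There is a unique solution $\Psi_k$ of $\Psi_k\circ F=\tau\circ\Psi_k$ obtained from $\ti\Psi$ by replacing $w$ with $y-\ga_k$, and each coefficient in $\C((x))$ with a holomorphic function on $\Omega_k$ asymptotic to it. Uniqueness holds order by order, and persists when $R$ is increased.
\end{prop}

Thus $\Psi_k$ is a formal series in $y-\ga_k$. By uniqueness, $\ga_2=\ga_0$ and
\begin{equation}\label{mono}
\Psi_2=M\circ\Psi_0,\qquad M(t,Y)=(t-2\pi\I\rho,\ e^{-2\pi\I\al}Y).
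\end{equation}

\subsection{Series in the variables $(t,Y)$}

We write maps and formal series in the form
\[
A(t,Y)=\big(t+A_0,\ Y_1(1+A_1),\dots,Y_\nu(1+A_\nu)\big),\qquad A_j=\sum_{n+e_j\in\N^\nu}A_{j,n}(t)Y^n .
\]
The \emph{degree} of a term is $d=|n|\ge-1$. We call $A$ \emph{tangent} if all its terms have degree $\ge1$. Tangent series form a group. We call $A$ \emph{periodic} if
\[
A_{j,n}(t)=\sum_{\om\,:\,(n,\om)\in\LL}A_{j,n,\om}\,e^{\I\om t}.
\]
This is the form of the Fourier--Taylor expansion of a holomorphic map commuting with $\tau$. The indices $(n,\om)$ add up under composition. If $A(t,Y)=(t',Y')$, we set
\[
\Delta_rA=|t'-t|+|Y'-Y|/r .
\]

Keeping only the leading term of each component of $\Psi_k$, we get a holomorphic chart
\[
\chi_k(x,y)=\big(t_k(z),\ L_k(z)(y-\ga_k)\big).
\]
Here $L_k^{\pm1}$ has polynomial growth. The function $t_k=z-\rho\log z+O(1)$ is univalent on a smaller sector, whose image contains a neighbourhood of fixed width of
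\[
\Sigma_k=\{t\mid|\arg((-1)^kt-R_1)|<2\pi/3\}
\]
if $R_1$ is large. We put
\[
F_k=\chi_kF\chi_k\ii,\qquad\Theta_k=\Psi_k\chi_k\ii,\qquad X_k=\chi_{k+1}\chi_k\ii .
\]
The last map is considered for $k=0,1$, in the part of $\Sigma_k\cap\Sigma_{k+1}$ where the \emph{height} $\eta=(-1)^k\IM t$ is large. The following properties come directly from the definitions.

\smallskip
\noindent-- $\Theta_k$ is a tangent series whose coefficients have polynomial growth, and $\Theta_kF_k=\tau\Theta_k$.

\smallskip
\noindent-- The maps $\tau^{\mp1}F_k^{\pm1}$ are tangent, and for some $m_0$ they are holomorphic with
\begin{equation}\label{Fk}
|\tau^{\mp1}F_k^{\pm1}-\id|\le1\quad\text{on}\quad\{t\in\Sigma_k,\ |Y|<|t|^{-m_0}\}.
\end{equation}

\noindent-- There are flat functions $\xi$, $Q$, $g$ such that
\begin{equation}\label{Xk}
X_k(t,Y)=\big(t+\xi(t),\ Y+Q(t)Y+g(t)\big).
\end{equation}

\subsection{The Stokes series}

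We want to define $S_k=\Psi_{k+1}\Psi_k\ii=\Theta_{k+1}X_k\Theta_k\ii$ for $k=0,1$. If $\Gamma$ converges then $g=0$, and this is an ordinary composition of series in $Y$. In general $g$ is only exponentially small, and we work in a completion. Put
\[
c=\min\{\om>0\mid e^{\pm\I\om}\in\{q_1,\dots,q_\nu\}\},\qquad b=c/2,\qquad\om'=(-1)^k\om .
\]

A \emph{horn germ} is a map $A$ which, for every $C$, is holomorphic on the horn $\{|\RE t|<C,\ |Y|<Ce^{-b\eta}\}$ for $\eta$ large, and satisfies $\Delta_{e^{-b\eta}}A\to0$ there as $\eta\to\infty$. By the Cauchy inequalities, horn germs form a group $\cH$. Those with $\Delta_{e^{-b\eta}}A=O(e^{-p\eta})$ form a normal subgroup $\cH_p$. These groups are normalized by $\cD$, which contains $\tau$. Let $\widehat\cH=\varprojlim\cH/\cH_p$.

Two kinds of series define elements of $\widehat\cH$ through their truncations, compatibly with composition.

\smallskip
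\noindent-- The tangent series whose coefficients of degree $d$ are $O(\eta^{C_d}e^{\ka d\eta})$ for bounded $\RE t$, with $\ka<b$. The $\Theta_k$ are examples.

\smallskip
\noindent-- The periodic series whose monomials have positive \emph{weight} $b|n|+\om'$, with finitely many monomials below any given weight. They form a group $\cG_k$. A monomial of weight $p$ has size $e^{-p\eta}$ on the horn. The terms of lowest weight cannot cancel, so $\cG_k$ embeds in $\widehat\cH$.

\begin{prop}\label{prop:S}
For $k=0,1$, the map $X_k$ is a horn germ, and the element $S_k=\Theta_{k+1}X_k\Theta_k\ii$ of $\widehat\cH$ belongs to $\cG_k$. All its monomials have $\om'>0$.
\end{prop}

We call $S_0,S_1$ the \emph{Stokes series} of $(F,\ti\Psi)$. Replacing $\ti\Psi$ with $D\ti\Psi$ replaces $S_k$ with $DS_kD\ii$.

\section{Solution of the classification problem}\label{sec:main}

\subsection{Convergence of formal conjugacies}

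Let $\ti H$ be a formal conjugacy between germs $F$ and $F'$ of type $(q,\al)$. Choose formal integrals with $\ti\Psi=\ti\Psi'\circ\ti H$. Objects attached to $F'$ carry a prime.

\begin{thm}\label{thm:P}
Assume \eqref{P}. Then $\ti H$ converges if and only if $S_0=S_0'$ and $S_1=S_1'$.
\end{thm}

\begin{thm}\label{thm:B}
Assume \eqref{B} and $S_0=S_1=\id$. Then $\ti H$ converges if and only if $S_0'=S_1'=\id$.
\end{thm}

The tangent series $E_k=\Theta_k'^{-1}\Theta_k$ conjugates $F_k$ to $F'_k$. Let $a=R_1+10$ and $V_k=\{|\RE t-(-1)^ka|\le1\}$. In Section~\ref{sec:est} we prove:

\begin{prop}\label{prop:key}
Under the hypotheses of either theorem, suppose that $S_k=S'_k$ for $k=0,1$. Then there is $m$ such that, for $k=0,1$, the coefficients of degree $d$ of $E_k$ are bounded by $|t|^{md}$ on $V_k$. Moreover $E_k$ and $E_{k+1}$ converge to horn germs, and $E_{k+1}X_k=X'_kE_k$ in $\cH$.
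\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:P} and~\ref{thm:B}]
Suppose that $\ti H$ converges to $H$. By uniqueness in Proposition~\ref{prop:lift}, $H$ maps the graph of $\ga_k$ into that of $\ga_k'$, and $\Psi_k=\Psi'_kH$. So $E_k=\chi_k'H\chi_k\ii$ is a horn germ and $E_{k+1}X_k=X_k'E_k$. This gives $S_k=S_k'$, without using \eqref{P} or \eqref{B}.

Conversely, suppose that the Stokes series agree. We first extend $E_k$ to the sector, for $k=0,1$. Let $t\in\Sigma_k$ be large and at distance $\ge2$ from $\partial\Sigma_k$. There is an integer $l=O(|t|)$ with $|\RE(t+l)-(-1)^ka|\le1/2$, and the segment $[t,t+l]$ stays at distance $\ge2$ from $\partial\Sigma_k$. By \eqref{Fk} and the Schwarz lemma, each iterate along this segment multiplies $|Y|$ by $1+O(|t|^{2m_0}|Y|)$ and adds $\pm1+O(|t|^{m_0}|Y|)$ to the first coordinate. Hence, for $m'$ large and $|Y|<|t|^{-m'}$, the map $F_k'^{-l}E_kF_k^l$ is defined, moves $t$ by less than $1$, and at most doubles $|Y|$. Its Taylor series in $Y$ is $E_k$, which therefore converges there.

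Let $p$ be the Taylor polynomial of $\ti\ga$ of large degree $m''$, and let
\[
U=\{0<|x|<x_0,\ |y-p(x)|<|x|^{m''}\}
\]
with $x_0$ small. The map $H_k=\chi_k'^{-1}E_k\chi_k$ is holomorphic and bounded on the part of $U$ where $|\arg z-k\pi|<3\pi/5$. We have $H_2=H_0$ by \eqref{mono}. By Proposition~\ref{prop:key}, $H_{k+1}=H_k$ on an open subset of their connected overlap, hence on all of it. The $H_k$ thus define a bounded holomorphic map $H$ on $U$. It follows that $K(x,v)=H(x,p(x)+x^{m''}v)$ extends holomorphically across $x=0$.

Expand $H=\Psi_0'^{-1}\Psi_0$ in powers of $y-\ga_0$. Each coefficient is obtained from $\ga'_0$ and the coefficients of $\Psi_0$ and $\Psi_0'$ by finitely many algebraic operations, differentiations, and compositions with $t_0'^{-1}t_0=z+O(1)$. So it is asymptotic to the corresponding coefficient of $\ti H(x,\ti\ga(x)+w)$. As $(\ti\ga-p)/x^{m''}=O(x)$, the Taylor series of $K$ is therefore $\ti H(x,p(x)+x^{m''}v)$. Hence the coefficient of $x^ly^n$ in $\ti H(x,p(x)+y)$ is at most $C^{l+(m''+1)|n|}$, and $\ti H$ converges.
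\end{proof}

\subsection{Consequences}

\begin{cor}[Simply resonant germs]
Let $(1,q)$ be simply resonant.
\begin{itemize}
\item[(i)] Under \eqref{P}, two germs with the same $(q,\al,\rho)$ are analytically conjugate if and only if there is $D\in\cD$ with $S_k'=DS_kD\ii$ for $k=0,1$.
\item[(ii)] Under \eqref{P} or \eqref{B}, a germ is analytically conjugate to its normal form \eqref{NF} if and only if $S_0=S_1=\id$.
\end{itemize}
\end{cor}

\begin{proof}
The normal form has the formal integral $(z-\rho\log z,z^{-\al}y)$, so its Stokes series are trivial. The flow of $X_*$ and the diagonal linear maps in $y$ commute with $F_*$ and induce all of $\cD$. Hence any two formal integrals of $F$ and $F'$ correspond under some formal conjugacy. Finally, every conjugacy maps $\Gamma$ to $\Gamma'$, by uniqueness of these curves.
\end{proof}

\begin{cor}[Formal principle]
Assume \eqref{P} and $\Gamma=\Gamma'=\{y=0\}$. If each coefficient of a formal conjugacy $\ti H=\sum_nH_n(x)y^n$ is a convergent series in $x$, then $\ti H$ converges.
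\end{cor}

\begin{proof}
The truncation $H^N$ of $\ti H$ at order $N$ in $y$ is holomorphic. By uniqueness, $\Psi_k$ and $\Psi'_kH^N$ agree up to order $N$. For each $p$ we get $S_k=S_k'$ modulo $\cH_p$ by taking $N$ large.
\end{proof}

We shall use the following fact twice.

\begin{lem}\label{lem:BW}
Consider a formal power series whose coefficients of order $l$ are polynomials of degree $\le l$ in a parameter $s\in\C$. If it converges for a set of $s$ of positive area, then its derivative with respect to $s$ at $s=0$ converges.
\end{lem}

\begin{proof}
On some compact set of positive area, the coefficients of order $l\ge1$ are bounded by $C^l$. By Bernstein's lemma \cite[Thm~5.5.7]{Ra} they are bounded by $C'^l$ on the unit disc. Apply the Cauchy inequality.
\end{proof}

\begin{cor}[Embedding in a flow]
Let $F$ be tangent to the identity, with a characteristic direction as in Example~\ref{ex:tangent} that satisfies \eqref{P} or \eqref{B}. Its formal infinitesimal generator $\ti X$ converges if and only if the Stokes series along this one direction are trivial.
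\end{cor}

\begin{proof}
The formal map $\exp(s\ti X)$ commutes with $F$ and preserves $\Gamma$. Its $2$-jet shows that it acts on formal integrals by $(t,Y)\mapsto(t+s,Y)$. This multiplies the coefficients of $S_k$ by $e^{-\I\om s}$, and $\om\ne0$ by Proposition~\ref{prop:S}. So $\exp(s\ti X)$ converges for all $s$ if and only if $S_0=S_1=\id$. Lemma~\ref{lem:BW} concludes.
\end{proof}

\subsection{Incompleteness for rational residues}

\begin{thm}\label{thm:C}
Let $q\in\C$ have modulus $1$ and not be a root of unity. Let $\al=p/l$ with positive integers $p,l$. For every $s\in\C$ the germ
\[
F^{[s]}(x,y)=\Big(\frac x{1+x},\ q\,(1+x)^\al\,y\,\exp\frac{s\,y^l}{1-y^l}\Big)
\]
is formally conjugate to $F^{[0]}=F_*$ and has trivial Stokes series. For almost every $s$ it is not analytically conjugate to $F_*$.
\end{thm}

\begin{proof}
In the variables $z$ and $Y=z^{-\al}y$ the germ is $(z+1,qYe^{su})$, with $u=\sum_{n\ge1}z^{pn}Y^{ln}$. The map $(x,ye^\psi)$ conjugates it to $F_*$ when $\psi\circ F^{[s]}-\psi=-su$. For $\psi=\sum_{n\ge1}\psi_n(z)Y^{ln}$ this reads
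\[
q^{ln}\psi_n(z+1)-\psi_n(z)=-sz^{pn}-\sum_{n'<n}c_{n,n'}(s)\,z^{p(n-n')}\psi_{n'}(z+1),
\]
where $c_{n,n'}$ is a polynomial of degree $\le n-n'$ vanishing at $0$. Since $q^{ln}\neq1$, induction gives unique polynomial solutions $\psi_n$. They have degree $\le pn$ in $z$ and $\le n$ in $s$, and they vanish for $s=0$. Thus $\psi=\sum_n x^{pn}\psi_n(1/x)y^{ln}$ lies in $\C[x][[y]]$. The formal integral $(z,Ye^\psi)$ is its own lift on each sector, so $S_0=S_1=\id$.

The coefficient of $x^{pn}y^{ln}$ in $\partial_s\psi|_{s=0}$ is the value at $z=0$ of the polynomial $-(q^{ln}e^{\partial_z}-1)\ii z^{pn}$. By partial fractions it equals
\[
(pn)!\sum_{\zeta\,:\,q^{ln}e^\zeta=1}\zeta^{-pn-1}.
\]
For infinitely many $n$, one of the $\zeta$ has modulus $\le1$. The others then contribute at most $2\sum_{j\ge1}(2\pi j-1)^{-2}<1/2$ to the sum. So $\partial_s\psi|_{s=0}$ diverges, and by Lemma~\ref{lem:BW} $\psi$ diverges for almost every $s$. By Proposition~\ref{prop:formal}, any other formal conjugacy to $F_*$ differs from this one by a holomorphic symmetry of $F_*$.
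\end{proof}

\section{Normalization on thin tubes}\label{sec:thin}

Neither \eqref{P} nor \eqref{B} is assumed in this section.

\subsection{A linear lemma}

\begin{lem}\label{lem:solve}
Let $J\subset\R$ be an open interval, $|\mu|=1$ and $\sigma\ge0$. Put
\[
B=\{|\RE t|<\tfrac14,\ \IM t\in J\},\qquad B^+=\{-\tfrac14<\RE t<\tfrac54,\ \IM t\in J\}.
\]
There is a linear operator $g\mapsto\ph$, defined on the holomorphic functions on $B$ for which the supremum below is finite, such that $\ph$ is holomorphic on $B^+$, $\mu\ph(t+1)-\ph(t)=g(t)$ on $B$, and
\[
|\ph(t)|\le Ce^{\sigma|\IM t|}\sup_{s\in B}\,(1+|\IM s|)^2e^{-\sigma|\IM s|}|g(s)| .
\]
The constant $C$ is absolute. In particular it does not depend on $\mu$.
\end{lem}

\begin{proof}
Let $\vartheta$ be a smooth function of $\RE t$, equal to $0$ for $\RE t\le-1/8$ and to $1$ for $\RE t\ge1/8$. For $t\in B$ put $\ph_*(t)=(\vartheta(t)-1)g(t)$ and $\ph_*(t+1)=\mu\ii\vartheta(t)g(t)$. Extended by $0$, this is a smooth solution on $B^+$.

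For $s\in B$ define $\om(s)$ by $e^{\I\om(s)}=\mu\ii$, with $\om(s)\in[-\sigma,2\pi-\sigma)$ if $\IM s\ge0$ and $\om(s)\in[\sigma,2\pi+\sigma)$ otherwise. Set
\begin{gather*}
\ph(t)=\ph_*(t)-\frac1\pi\iint_B K_{\om(s)}(t-s)\,g(s)\,\bar\partial\vartheta(s)\,\mathrm dA(s),\\
K_\om(u)=\frac{2\pi\I\,e^{\I\om u}}{e^{2\pi\I u}-1}.
\end{gather*}
The kernel has residue $1$ at $0$ and satisfies $\mu K_\om(u+1)=K_\om(u)$. So $\ph$ is holomorphic and is still a solution. Moreover
\[
|K_\om(u)|\le C\big(1+\dist(u,\Z)\ii\big)\,e^{-\om\IM u}\min(1,e^{2\pi\IM u}).
\]
By the choice of $\om(s)$, the product of the last two factors is at most $e^{\sigma\IM u}$ if $\IM s\ge0$, and at most $e^{-\sigma\IM u}$ otherwise. For $u=t-s$ it is at most $e^{\sigma(|\IM t|-|\IM s|)}$ in both cases. The estimate follows by integration.
\end{proof}

\begin{lem}\label{lem:exp}
In \eqref{Xk} we have $g(t)=O(e^{-c\eta})$ for bounded $\RE t$. In particular $X_k$ is a horn germ.
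\end{lem}

\begin{proof}
We have $F_{k+1}X_k(t,0)=X_k(t+1,0)$. By \eqref{Fk} this gives $g(t+1)=q(I+E(t))g(t)$, with a flat holomorphic matrix $E$. Apply Lemma~\ref{lem:solve} entrywise, with $\sigma=0$, on a half-strip of large height placed at any abscissa. The contraction principle gives a solution of
\[
q\ii W(t+1)q-W(t)=E(t)(I+W(t)),\qquad \|W\|\le1/2 .
\]
Then $\zeta=(I+W)\ii g$ satisfies $\zeta(t+1)=q\zeta(t)$ and tends to $0$. The Fourier expansion of $\zeta_j$ therefore contains only frequencies with $e^{\I\om}=q_j$ and $\om'>0$. For these, $\om'\ge c$.
\end{proof}

\subsection{The normalizing maps}

From now on $\ka>0$ is a small parameter, less than $\min(1,b)$, and constants do not depend on it. Let $r_\ka=\ka^{2m_0+3}$.

\begin{Def}
A family of maps $A^\ka$ is \emph{small over} a set $V\subset\C$, which may depend on $\ka$, if there is $\delta>0$ such that for small $\ka$ the map $A^\ka$ is holomorphic on the tube
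\[
\{\dist(t,V)<\delta,\ |Y|<\delta\,r(t)\},\qquad r(t)=r_\ka e^{-\ka|\IM t|},
\]
and $\Delta_{r(t)}A^\ka=O(\ka)$ there.
\end{Def}

Near any $t_0$, dividing $Y$ by $r(t_0)$ turns such a family into maps that are $O(\ka)$-close to the identity on a fixed polydisc. Hence small families are stable under composition and inversion. Conjugation by an element of $\cD$ only translates $V$. By \eqref{Fk} and the Schwarz lemma, $\tau^{\mp1}F_k^{\pm1}$ is small over any subset of $\Sigma_k$ that has bounded real part and stays away from $\partial\Sigma_k$.

\begin{prop}\label{prop:thin}
For $k=0,1$ there are tangent maps $\Phi_k=\Phi_k^\ka$ with $F_k\Phi_k=\Phi_k\tau$. They are small over $V_k$ and, for every $C$, over $\{|\RE t|\le C,\ |\IM t|\ge R_C\}$ with $R_C$ large enough.
\end{prop}

\begin{proof}
Write $F_k=\tau\circ(\id+f)$ and $\Phi_k=\id+\ph$. Index the coefficients as in Section~\ref{sec:formal}. The equation becomes
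\begin{equation}\label{fix}
q^n\ph_{j,n}(t+1)-\ph_{j,n}(t)=\big(f\circ(\id+\ph)\big)_{j,n}(t).
\end{equation}
We work on $B=\{|\RE t-(-1)^ka|<1/4\}$, with series having only terms of degree $\ge1$, and with the norm
\[
\|\ph\|=\sum_{j,n}r_\ka^{|n|}\sup_Be^{-\ka|n||\IM t|}|\ph_{j,n}(t)| .
\]
Its weights are multiplicative in $n$.

By \eqref{Fk}, the coefficient of $u^lY^{n+e_j}$ in the $j$th component of $f(t+u,Y)$ is at most $2^{-l}(|t|+2)^{2m_0d}$, where $d=|n|\ge1$. On $B$ we have
\[
(1+|\IM t|)^2\,(|t|+2)^{2m_0d}\,r_\ka^de^{-\ka d|\IM t|}\le(C\ka)^d .
\]
If $\|\ph\|\le1$, substituting $\id+\ph$ multiplies this bound by at most $2^{d+1}$. The number of pairs $(j,n)$ of degree $d$ is at most $C^d$. So $f\circ(\id+\ph)$ has norm $O(\ka)$, even with the extra weight $(1+|\IM t|)^2$.

Now apply Lemma~\ref{lem:solve} to each coefficient, with $\mu=q^n$ and $\sigma=\ka|n|$. Equation \eqref{fix} becomes a fixed point problem for a holomorphic map from the unit ball to a ball of radius $O(\ka)$. For small $\ka$ this map is a contraction of the ball of radius $1/2$. By Lemma~\ref{lem:solve}, the fixed point extends with norm $O(\ka)$ to a strip of width $3/2$. The formula $\Phi_k=(F_k^l\tau^{-l})(\tau^l\Phi_k\tau^{-l})$, with $l$ bounded, extends it to the stated regions.
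\end{proof}

We set $\Phi_2=M\Phi_0M\ii$, which conjugates $\tau$ to $F_2$. As $\ka<b$, each $\Phi_k$ is a horn germ, and is represented in $\widehat\cH$ by its Taylor series.

\subsection{Narrow series and transition maps}

Call a periodic series \emph{narrow} if it is tangent and all its monomials satisfy $|\om|\le\ka|n|$. Narrow series form a subgroup of both $\cG_0$ and $\cG_1$.

\begin{lem}\label{lem:narrow}
The series $P_k=\Theta_k\Phi_k$ is narrow, and $P_2=MP_0M\ii$.
\end{lem}

\begin{proof}
Let $k=0$ or $1$. The series $P_k$ is tangent and commutes with $\tau$, so its coefficients have Fourier expansions on $V_k$. Those of degree $d$ are $O(|t|^{C_d}e^{\ka d|\IM t|})$. Letting $\IM t\to\pm\infty$ shows that the frequencies $|\om|>\ka d$ are absent. The case $k=2$ follows from \eqref{mono}.
\end{proof}

Fix $\eps>0$ and put $h=\eps/\ka$.

\begin{lem}\label{lem:T}
For $k=0,1$, the map $T_k=\Phi_{k+1}\ii X_k\Phi_k$ and its inverse belong to $\cG_k$. Their monomials of degree $d$ satisfy $\om'\ge-\ka d$, and $\om'\ge c'$ if $d\le0$, with a constant $c'>0$. Their coefficients are bounded by
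\begin{equation}\label{Tcoef}
C(\delta r_\ka)^{-d}e^{(\ka d+\om')h/2}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{Xk} and Lemma~\ref{lem:exp}, $X_k$ is small over $\{|\RE t|\le2,\ \eta\ge h/2\}$. Indeed $e^{-ch/2}$ is smaller than any power of $\ka$. So $T_k^{\pm1}$ is small over this set. It commutes with $\tau$, hence is the sum of a periodic series.

The Cauchy inequalities at height $\eta\ge h/2$ bound the coefficients by $C(\delta r_\ka)^{-d}e^{(\ka d+\om')\eta}$. Taking $\eta=h/2$ gives \eqref{Tcoef}. Letting $\eta\to\infty$ gives $\om'\ge-\ka d$, so there are finitely many monomials below any weight. The map $T_k^{\pm1}$ is a horn germ, so the Cauchy inequalities on the horn show that all weights are positive. In particular $\om'>0$ when $d\le0$. These frequencies lie in finitely many fixed arithmetic progressions, which gives $c'$.

Finally, the series converges normally on the horn at any large height. Its terms of weight $>p$ therefore contribute $O(e^{-p\eta})$, and the series represents $T_k^{\pm1}$ in $\widehat\cH$.
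\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:S}]
In $\widehat\cH$ we have
\begin{equation}\label{SPT}
S_k=P_{k+1}T_kP_k\ii ,
\end{equation}
and the three factors are in $\cG_k$. It remains to show that $\om'>0$.

Truncate $\Theta_k$ and $\Theta_{k+1}$ at degree $N$ in the definition of $S_k$. The two truncations have a flat difference. So the resulting map differs from the identity by a flat term on a tube $|Y|<|t|^{-C_N}$, and its Taylor coefficients are flat. For $N$ large this map equals $S_k$ modulo $\cH_p$. Take $p>b|n|$. Then the finite sum of the terms $(S_k)_{j,n,\om}e^{\I\om t}$ of weight $<p$ tends to $0$ as $\eta\to\infty$, which forces $\om'>0$.
\end{proof}

\section{Estimates}\label{sec:est}

We now assume the hypotheses of Proposition~\ref{prop:key}, and use the same constants for $F$ and $F'$. The narrow series
\[
G_k=G_k^\ka=P_k'^{-1}P_k=\Phi_k'^{-1}E_k\Phi_k
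\]
express the conjugacy in the thin charts. By \eqref{SPT}, the equality of the Stokes series gives
\begin{equation}\label{loop}
G_1=T_0'G_0T_0\ii\ \text{ in }\cG_0,\qquad G_2=T_1'G_1T_1\ii\ \text{ in }\cG_1 .
\end{equation}
We also have $G_2=MG_0M\ii$.

Let $\ka$ run through the small negative powers of $2$. A family of narrow series is \emph{moderate} if, for some $m$, its coefficients of degree $d$ are at most $\ka^{-md}$ for all $d$ and all small $\ka$. Our aim is to prove that $G_0$ and $G_1$ are moderate.

\subsection{Majorant norms}

For a periodic series $A$, $r>0$, $s\in\R$ and $\beta\ge0$, put
\[
\|A\|_{r,s,\beta}=\sum_{j,n,\om}|A_{j,n,\om}|\,r^{|n|}e^{-\om s}e^{\beta(|n|+1+|\om|)} .
\]
Substituting a series $B$ in a monomial $Y^{n+e_j}e^{\I\om t}$ multiplies it by $e^{\I\om B_0}$ and by at most $|n|+1$ factors $1+B_l$. Hence
\begin{equation}\label{comp}
\|B\|_{r,s,0}\le\beta\quad\Longrightarrow\quad\|A\circ B\|_{r,s,0}\le\|B\|_{r,s,0}+\|A\|_{r,s,\beta}.
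\end{equation}
We write $G^{[N]}$ for the truncation of $G$ to degrees $\le N$, and $|G|_{r,N}=\|G^{[N]}\|_{r,0,0}$.

Two consecutive scales are compared by $Z=(\Phi_0^{\ka/2})\ii\Phi_0^\ka$. By the Schwarz lemma, $\Phi_0^{\ka/2}$ is small over $V_0$ as a family in $\ka$. So $Z$ is tangent, is small over $V_0$, and commutes with $\tau$. As in Lemma~\ref{lem:narrow}, $Z^{\pm1}$ is narrow, and its coefficients of degree $d$ are at most $(C/r_\ka)^d$. Moreover
\begin{equation}\label{scale}
G_0^\ka=Z'^{-1}G_0^{\ka/2}Z .
\end{equation}

\begin{lem}\label{lem:small}
Let $s_\ka=\ka r_\ka$, and fix $K>1$ and $N$. The quantities
\[
|G_k|_{r,N},\qquad\|T_k^{\pm1}\|_{r,(-1)^kh,2},\qquad\|Z^{\pm1}\|_{r,0,2}
\]
tend to $0$ with $\ka$, uniformly for $s_\ka/K\le r\le Ks_\ka$. The same holds for $T'_k$ and $Z'$.
\end{lem}

\begin{proof}
For the first quantity we may assume $k\le1$. Work near a unit real segment in $V_k$. There the coefficients of $E_k$ do not depend on $\ka$, and those of degree $d$ of $\Phi_k$ and $\Phi_k'^{-1}$ are $O(r_\ka^{-d})$. Degrees add up under composition. So for each fixed $d$ the coefficients of degree $d$ of $G_k$ are $O(r_\ka^{-d})$, and $|G_k|_{r,N}=O(\ka)$.

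For the second, fix $(j,n)$ and sum over $\om$, which runs in a progression of step $2\pi$. By Lemma~\ref{lem:T} and $\ka h=\eps$, the sum is at most $(C\ka)^d$ if $d\ge1$. It is $O(\ka\ii e^{-c'(h/2-2)})$ if $d\le0$. The total tends to $0$. The third quantity is at most $\sum_{d\ge1}(C\ka)^d$.
\end{proof}

\subsection{The case of condition (P)}

\begin{prop}\label{prop:P}
Under \eqref{P}, the families $G_0$ and $G_1$ are moderate.
\end{prop}

\begin{proof}
Let $\lambda>1$ and $\Lambda$ be the smallest and the largest of the numbers $e^{2\pi|\IM\al_j|}$. Put
\[
\eps=\frac{\log\lambda}{11},\qquad\theta_\ka=\frac{b-\ka}{b+\ka}.
\]
Say that $G$ is \emph{$(r,N)$-bounded} if $|G|_{r,N}\le1$. In the four steps below, $r/s_\ka$ stays in a fixed compact subset of $(0,\infty)$, and $\ka\le\ka_0$. It is essential that $\ka_0$ does not depend on $N$.

\smallskip
\emph{(a) If $|G_k|_{r,N}\le2\Lambda$, then $G_k$ is $(re^{-\eps},N)$-bounded.}
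Fix $N_0$ with $2\Lambda e^{-\eps N_0}\le1/2$. At radius $re^{-\eps}$, the degrees $>N_0$ contribute at most $1/2$. So do the degrees $\le N_0$, by Lemma~\ref{lem:small}.

\smallskip
\emph{(b) If one of $G_k$, $G_{k+1}$ is $(r,N)$-bounded, the other is $(re^{-4\eps},\theta_\ka N)$-bounded.}
The two cases are symmetric, so suppose that $G_k$ is bounded. Consider
\[
A=T_k'\,G_k^{[N]}\,T_k\ii .
\]
Let $r_1=re^{-2\eps}$ and $s=(-1)^kh$. By Lemma~\ref{lem:small}, $\beta=\|T_k\ii\|_{r_1,s,0}$ tends to $0$. Narrow monomials of degree $d$ have $|\om s|\le\eps d$, so
\[
\|G_k^{[N]}\|_{r_1,s,\beta}\le|G_k|_{r_1e^{\eps+3\beta},N}\le1 .
\]
Two applications of \eqref{comp}, with Lemma~\ref{lem:small}, give $\|A\|_{r_1,s,0}\le1+o(1)\le2$.

The monomials removed from $G_k$ have weight $>(b-\ka)N$. By \eqref{loop}, $A$ and $G_{k+1}$ therefore have the same monomials up to that weight. The monomials of $G_{k+1}$ of degree $\le\theta_\ka N$ are narrow, so their weight is at most $(b+\ka)\theta_\ka N=(b-\ka)N$. They all occur in $A$ with the same coefficients. Using $|\om s|\le\eps d$ again, we get $|G_{k+1}|_{re^{-3\eps},\theta_\ka N}\le2$. Now apply (a).

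\smallskip
\emph{(c) If the $\IM\al_j$ are negative and $G_2$ is $(r,N)$-bounded, then $G_0$ is $(\lambda re^{-2\eps},N)$-bounded. If they are positive, the same holds with $G_0$ and $G_2$ exchanged.}
The passage from one series to the other multiplies each coefficient by $\exp(\mp2\pi\I(\al\cdot n+\I\rho\om))$. Since $n+e_j\in\N^\nu$, this factor has modulus at most $\Lambda\lambda^{-d}e^{2\pi|\rho|\ka d}\le\Lambda(e^\eps/\lambda)^d$. Apply (a).

\smallskip
\emph{(d) If $G_0^{\ka/2}$ is $(r,N)$-bounded, then $G_0^\ka$ is $(re^{-2\eps},N)$-bounded.}
All the series in \eqref{scale} are tangent, so we may truncate $G_0^{\ka/2}$ at degree $N$. Then \eqref{comp} and Lemma~\ref{lem:small} give $|G_0^\ka|_{re^{-\eps},N}\le2$. Apply (a).

\smallskip
A \emph{turn} consists of two steps (b) and one step (c), taken in the direction dictated by the sign of the $\IM\al_j$. As $\lambda=e^{11\eps}$, it shows that if $G_0$ is $(r,N)$-bounded, then $G_0$ is $(re^\eps,\theta_\ka^2N)$-bounded.

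The ratio $s_\ka/s_{\ka/2}$ is constant. So step (d), followed by a fixed number $\ell$ of turns, gives for all $\ka\le\ka_0$ and all $N$
\[
G_0^{\ka/2}\text{ is $(s_{\ka/2},N)$-bounded}\quad\Longrightarrow\quad G_0^\ka\text{ is $(s_\ka,\theta_\ka^{2\ell}N)$-bounded.}
\]
Since $\theta_\ka=1-O(\ka)$, the product $\theta$ of the $\theta_\ka^{2\ell}$ over all dyadic $\ka\le\ka_0$ is positive.

Let $N$ be arbitrary. By Lemma~\ref{lem:small}, $G_0^{\ka'}$ is $(s_{\ka'},N)$-bounded once $\ka'$ is small enough in terms of $N$. Going up through the scales, we find that $G_0^\ka$ is $(s_\ka,\theta N)$-bounded for every $\ka\le\ka_0$. Letting $N\to\infty$ gives $\|G_0^\ka\|_{s_\ka,0,0}\le1$. By (b), $G_1^\ka$ satisfies the same bound at radius $s_\ka e^{-4\eps}$.
\end{proof}

\subsection{The case of condition (B)}

When the Stokes series are trivial, one turn around the origin defines an actual germ of diffeomorphism, and we have to linearize it. We use the Bruno--R\"ussmann theorem in the following form, which is given by the majorant in the proof of \cite[Thm~4]{FMS}.

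\begin{quote}\itshape
Let $\mu\in(\C^*)^{\nu+1}$ be non-resonant and satisfy Bruno's condition. There is $C(\mu)$ with the following property. If $f=O(u^2)$ is holomorphic and bounded by $r$ on the polydisc of radius $r$, then the coefficients of order $l$ of the tangent-to-identity linearization of $\diag(\mu)\circ(\id+f)$ are at most $(C(\mu)/r)^{l-1}$.
\end{quote}

\begin{prop}\label{prop:B}
Under \eqref{B}, if all the Stokes series are trivial, then $G_0$ and $G_1$ are moderate.
\end{prop}

\begin{proof}
We first turn narrow series into power series. Write $q_j=e^{-\I\phi_j}$ with $0\le\phi_j<2\pi$. The elements of $\LL$ are the pairs $(n,\phi\cdot n+2\pi l)$ with $l\in\Z$. The linear forms
\[
|n|,\qquad n_2+|n|,\ \dots,\ n_\nu+|n|,\qquad l+4|n|
\]
are a basis of the dual lattice. On the index of a narrow monomial of degree $d$ we have $n_j\ge-1$ and $|l|\le d/2\pi+d+2\le4d$. So these forms are non-negative there, and their sum lies between $d$ and $Cd$.

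Let $(n^{(i)},\om^{(i)})$, $0\le i\le\nu$, be the dual basis of $\LL$, and put $u_i=Y^{n^{(i)}}e^{\I\om^{(i)}t}$. The components $A_j$ of a narrow series are power series in $u$ without constant term. Thus $A$ induces the tangent-to-identity formal diffeomorphism
\[
u_i\mapsto u_i\exp\Big(\I\om^{(i)}A_0+\sum_{j\ge1}n^{(i)}_j\log(1+A_j)\Big),
\]
compatibly with composition. The $A_j$ can be recovered from it, because the basis vectors are linearly independent. A narrow family is therefore moderate if and only if the induced maps are holomorphic and bounded by $1$ on a polydisc of radius $\ka^m$, for some $m$. In particular moderate families form a group.

The map $M\ii$ induces the diagonal linear map with eigenvalues
\[
\mu_i=\exp\big(2\pi\I(\al\cdot n^{(i)}+\I\rho\om^{(i)})\big).
\]
These do not depend on $\ka$. By \eqref{B} they are non-resonant and satisfy Bruno's condition.

Take $\eps=1$. By \eqref{SPT}, $T_k=P_{k+1}\ii P_k$ is narrow, so it is moderate by \eqref{Tcoef}. Since $P_2=MP_0M\ii$, we have
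\[
M\ii T_1T_0=P_0\ii M\ii P_0 .
\]
Thus $P_0\ii$ induces the formal linearization of the germ induced by $M\ii T_1T_0$. The quoted theorem applies with $r$ equal to a power of $\ka$, and shows that $P_0$ is moderate. So is $P_1=P_0T_0\ii$. The same holds for $F'$, hence for $G_k=P_k'^{-1}P_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

By Propositions~\ref{prop:P} and~\ref{prop:B}, the families $G_0$ and $G_1$ are moderate, and so is $G_2=MG_0M\ii$. For $m$ large they thus converge on $\{|Y|<2\varrho(t)\}$, where $\varrho(t)=\ka^me^{-\ka|\IM t|}$, and $\Delta_{\varrho(t)}G_k=O(\ka)$ there.

For $k=0,1$ it follows that $E_k=\Phi_k'G_k\Phi_k\ii$ converges for $t\in V_k$ and $|Y|<\varrho(t)$, with $\Delta_{\varrho(t)}E_k\le1$. Its coefficients of degree $d$ are at most $\varrho(t)^{-d}$. But $E_k$ does not depend on $\ka$. For each $t$ we may choose an admissible $\ka$ of the order of $1/|t|$, which gives the bound $(C|t|^m)^d$. As $|t|\ge9$ on $V_k$, the constant is absorbed by increasing $m$.

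Now fix $\ka$. The $G_k$ are horn germs, hence so are the $E_k$. The horn germ $G_{k+1}T_kG_k\ii T_k'^{-1}$ commutes with $\tau$, and by \eqref{loop} it belongs to every $\cH_p$. All its Fourier--Taylor coefficients therefore vanish, and it is the identity. This is the relation $E_{k+1}X_k=X_k'E_k$. \qed

\appendix
\section{Construction of the formal integral and of its lifts}\label{app}

The arguments of this appendix are classical (compare \cite{Ec85,Ha}).

\begin{proof}[Proof of Proposition~\ref{prop:formal}]
Let $u$ be the vector of the coefficients of $w^n$, $|n|=N$, in $\ti t-z+\rho\log z$ (case $j=0$) or in $z^{\al_j}\ti Y_j$ (case $j\ge1$). The equation at order $N$ is
\begin{equation}\label{lin}
u=\mathsf C\,(u\circ\ti f)+v,\qquad\mathsf C=\diag\Big(\frac{q^n}{q_j}\big(1+(\al\cdot n-\al_j)x\big)\Big)+O(x^2),
\end{equation}
where $v$ is determined by the lower orders.

Divide by $x$ the rows for which $q^n=q_j$. The operator $u\mapsto u-\mathsf C\,(u\circ\ti f)$ then sends $x^l\xi$ to $x^l(\Lambda_l\xi+O(x))$ for each constant vector $\xi$. The matrix $\Lambda_l$ is diagonal. Its entries are $l-\al\cdot n+\al_j$ in these rows and $1-q^n/q_j$ in the others. By \eqref{NR}, an entry vanishes only for $n=e_j$ and $l=0$. So \eqref{lin} has a unique solution in Laurent series, except in two cases.

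If $j=N=0$, then $v=O(x^2)$ by the definition of $\rho$. There is a solution $u=O(x)$, and the others differ from it by constants. If $j\ge1$, the solution at order $0$ is $u=0$. At order $1$ we then have $v=0$, and the solutions are the multiples of one series $e_j+O(x)$.
\end{proof}

\begin{lem}\label{lem:sum}
Let $f$ and $\mathsf C$ be holomorphic on $\Omega_0$, with $R\ge1$, $|f(z)-z-1|\le1/10$ and $\|\mathsf C(z)\|\le1+K/|z|$. If $N$ is large in terms of $K$ and $v=O(z^{-N-1})$, then the equation $u=\mathsf C\,(u\circ f)+v$ has a unique solution $u=O(z^{-N})$. It satisfies $\sup|z^Nu|\le C\sup|z^{N+1}v|$, with $C$ depending only on $K$ and $N$. In particular $u$ is flat if $v$ is.
\end{lem}

\begin{proof}
The map $f$ sends $\Omega_0$ into itself, at distance $\ge1/2$ from the boundary. Along an orbit, $|z_l|$ is comparable to $|z|+l$. The product $\mathsf C(z_0)\cdots\mathsf C(z_{l-1})$ is therefore bounded by $K'(1+l/|z|)^{K'}$, with $K'$ depending only on $K$. Iterating the equation forces $u=\sum_{l\ge0}\mathsf C(z_0)\cdots\mathsf C(z_{l-1})v(z_l)$. This series converges and satisfies the bound.
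\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
In the coordinate $-x$, the germ $F\ii$ is of type $(q\ii,\al)$. So it is enough to treat $k=0$.

The map $f_*(z)=z+1+\rho/z$ is formally conjugate to $1/\ti f(1/z)$. Thus $\Gamma$ has a formal parametrization $\ti\pi=(1/z+\cdots,\ \cdots)$ with $F\circ\ti\pi=\ti\pi\circ f_*$. By the Borel--Ritt theorem, choose a holomorphic $\pi$ on $\Omega_0$ asymptotic to $\ti\pi$. The equation $F\circ(\pi+u)=(\pi+u)\circ f_*$ reads
\[
u=\mathsf C\,(u\circ f_*)+v+O(|u\circ f_*|^2),
\]
with $v$ flat and $\mathsf C=\mathrm dF(0)\ii+O(1/z)$. Since $\mathrm dF(0)$ is unitary, Lemma~\ref{lem:sum} applies. For $N$ large and then $R$ large, the contraction principle gives a solution with $|u|\le|z|^{-N}$. The lemma improves $O(z^{-N})$ to $O(z^{1-2N})$, so by iteration $u$ is flat.

The inverse of the first component of $\pi+u$ is $z+O(1)$. After increasing $R$, the invariant curve is therefore a graph $\ga_0$ over $\Omega_0$, asymptotic to $\ti\ga$. Along an orbit on another such graph, $w=y-\ga_0$ is flat and satisfies $|w_{l+1}|\ge(1-C/|z_l|)|w_l|$. This forces $w=0$, and proves uniqueness.

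In the coordinates $(z,y-\ga_0)$, the Taylor coefficients of $F$ are asymptotic to the formal ones. We solve the analogue of \eqref{lin} by induction on the order. Its data have the right asymptotic expansions on $\Omega_0$, because the derivatives of lower coefficients are evaluated at distance $\ge1/2$ from the boundary. Subtracting a Borel--Ritt realization of the formal solution leaves an equation with flat $v$. By Lemma~\ref{lem:sum} it has a unique flat solution, on a sector that does not depend on the order.
\end{proof}

\end{document}
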